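\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\I{{\mathcal I}}
\def\d{\partial}
\def\e{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\1{{\bf 1}}
\def\wto{\rightharpoonup}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem*{nota}{Notation}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem*{rema*}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Radiation and bound states for the $L^2$-critical NLS]
{Resolution into radiation and bound states for the $L^2$-critical
Schr\"odinger equation in dimension $n\ge5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing $L^2$-critical Schr\"odinger equation in space
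dimension $n\ge 5$, with arbitrary $L^2$ data. We prove that outside a set
of times of arbitrarily small density, every solution, global or not, is
asymptotically the sum of a free wave and of decoupled bound states, with
an error which goes to zero in $L^2$. A bound state is a weak solution,
defined for all time, which radiates neither in the past nor in the future.
We make no assumption of symmetry, size, regularity or blow-up rate. We
also show that, once the free wave is removed, no quadratic oscillation
occurs in the profile decomposition, along any sequence of times. As a
second application of the method, we obtain unconditional uniqueness in
$C_tL^2$, which Tao had proved for radial solutions. The main tool is a
double Duhamel estimate, averaged in time.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

We study the Cauchy problem
\begin{equation}\label{eq:NLS}
i\d_tu+\frac12\Delta u=F(u):=-|u|^{4/n}u\ ;\quad u_{\mid t=0}=u_0\in L^2(\R^n).
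\end{equation}
Set $U(t)=e^{i\frac t2\Delta}$ and $\gamma=2+4/n$. We call \emph{strong} a
solution in $C_tL^2_x\cap L^\gamma_{t,\rm loc}L^\gamma_x$. By \cite{CW},
\eqref{eq:NLS} has a unique maximal strong solution, defined on $[0,T)$ with
$T\le\infty$, and its mass $\|u(t)\|_{L^2}^2$ is constant. Let $Q$ be the
positive radial $H^1$ solution of $-\frac12\Delta Q+Q=Q^{1+4/n}$. If
$\|u_0\|_{L^2}<\|Q\|_{L^2}$, then $T=\infty$ and $u$ scatters: $U(-t)u(t)$
converges in $L^2$ (Dodson \cite{Dodson}). For larger mass, the soliton
resolution conjecture predicts that as $t\to T$, $u$ splits into a free wave
and modulated solitary waves.

For general $L^2$ solutions, the available description of $u(t)$ comes from
the profile decompositions of Merle and Vega \cite{MV} ($n=2$), Carles and
Keraani \cite{CK} ($n=1$) and B\'egout and Vargas \cite{BV} ($n\ge3$). It is
shown in \cite{CK} that along a sequence $t_k$ going to the blow-up time,
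$u(t_k)$ is a sum of concentrating profiles, of profiles carrying a
quadratic oscillation $e^{-i|x-x_k|^2/2\tau_k}$, and of a remainder whose
free evolution is small in $L^\gamma_{t,x}$. This leaves three questions.
Do the quadratic oscillations occur? Which functions can be profiles? Is the
remainder a fixed radiation term, or can it carry additional mass?

More is known for $H^1$ solutions. For masses close to that of $Q$, Merle and
Rapha\"el \cite{MR1,MR2} proved, under a spectral property, that the blow-up
profile is $Q$ and that it carries all the concentrated mass. For arbitrary
mass, Zhang \cite{Zhang} has recently proved that at a finite blow-up time,
$|u(t)|^2$ converges to a density $|u^*|^2$ plus finitely many Dirac masses.
Kwak and Kwon \cite{KK} obtained bounds on the blow-up rate at arbitrary
mass. These two results do not describe the part of the solution which
concentrates. The closest precedent for our work is Tao's theorem
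\cite{Tao07}: for $n\ge5$ and for powers strictly between the $L^2$-critical
and the $H^1$-critical ones, a solution which is bounded in $H^1$ splits into
a free wave and finitely many localized pieces, which approach a compact
attractor. There, the $H^1$ bound and the power fix the scale. For
\eqref{eq:NLS}, all scales and all velocities may be present, and they may
vary in time without any known control.

We answer the three questions above for $n\ge5$, the third one for most
times. In these dimensions $F$ maps $L^2$ to
$L^{2n/(n+4)}\subset H^{-2}$, so the following definition makes sense.

\begin{defin}\label{def:weak}
A \emph{weak solution} on an interval $I$ is a bounded, weakly continuous map
$u:I\to L^2(\R^n)$ which satisfies the equation in \eqref{eq:NLS} in the sense
of distributions. A \emph{bound state} is a weak solution $\Phi$ on $\R$ such
that
\[
U(-t)\Phi(t)\wto0\quad\text{in }L^2,\quad\text{as }t\to+\infty
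\text{ and as }t\to-\infty .
\]
\end{defin}

Solitary waves, at rest or moving, are bound states. A nonzero solution which
scatters in one time direction is not.

\begin{defin}\label{def:frame}
A \emph{frame} is a triple $g=(\rho,x_0,\xi)\in2^\Z\times\R^n\times\R^n$. It
acts on $L^2$ by
\[
gf(x)=\rho^{-n/2}e^{ix\cdot\xi}f\Big(\frac{x-x_0}{\rho}\Big).
\]
A family of sequences of frames $g^j_k=(\rho^j_k,x^j_k,\xi^j_k)$ is
\emph{orthogonal} if for $j\ne l$,
\[
\frac{\rho^j_k}{\rho^l_k}+\frac{\rho^l_k}{\rho^j_k}
+\frac{|x^j_k-x^l_k|}{\rho^j_k}+\rho^j_k|\xi^j_k-\xi^l_k|\to\infty
\quad\text{as }k\to\infty .
\]
\end{defin}

\begin{nota}
The lower density at $T$ of a set $E\subset[0,T)$ is
$\liminf_{a\to0}|E\cap[T-a,T)|/a$ if $T<\infty$, and
$\liminf_{a\to\infty}|E\cap[0,a]|/a$ if $T=\infty$. When a family indexed by
$j$ is finite, $\lim_{J\to\infty}$ means that $J$ is its cardinality.
\end{nota}

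\begin{theo}[Resolution]\label{theo:main}
Let $n\ge5$, $u_0\in L^2(\R^n)$, and let $u$ be the maximal strong solution
of \eqref{eq:NLS}, defined on $[0,T)$ with $T\le\infty$. Then $U(-t)u(t)$ has
a weak limit $u_+$ as $t\to T$, and the following holds.

\emph{i)} Every sequence $t_k\to T$ has a subsequence along which
\begin{equation}\label{eq:decomp}
u(t_k)=U(t_k)u_++\sum_{j=1}^Jg^j_k\Phi_j(0)+w^J_k ,\qquad
\lim_{J\to\infty}\limsup_{k\to\infty}\|U(\cdot)w^J_k\|_{L^\gamma(\R\times\R^n)}=0 .
\end{equation}
Here $(\Phi_j)$ is an at most countable family of bound states, and $(g^j_k)$
is an orthogonal family such that $(\rho^j_k)^2=O(\min(t_k,T-t_k))$ for each
$j$.

\emph{ii)} For every $\kappa>0$, there is a set $E_\kappa\subset[0,T)$, of
lower density at least $1-\kappa$ at $T$, such that if the times $t_k$ belong
to $E_\kappa$, then
\begin{equation}\label{eq:strong}
\lim_{J\to\infty}\limsup_{k\to\infty}\|w^J_k\|_{L^2}=0,\qquad
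\|u_0\|_{L^2}^2=\|u_+\|_{L^2}^2+\sum_j\|\Phi_j(0)\|_{L^2}^2 .
\end{equation}
\end{theo}

There is no time translation in \eqref{eq:decomp}, hence no profile with a
quadratic oscillation. By \eqref{eq:strong}, all the mass which is not
radiated is carried by bound states. For an $H^1$ solution blowing up in
finite time, $U(T)u_+$ is the function $u^*$ of \cite{Zhang}, and
\eqref{eq:strong} expresses the total mass of the Dirac measures as a sum of
masses of bound states. The mass quantization problem raised in \cite{MR2} is
thus reduced, for the total concentrated mass, to the classification of bound
states.

The next two results concern weak solutions. They are needed to identify and
describe the profiles, and they are of independent interest.

\begin{theo}[Unconditional uniqueness]\label{theo:uniq}
Let $n\ge5$.

\emph{i)} Every weak solution in $C(I;L^2)$ is a strong solution. In
particular, it is determined by its value at one time.

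\emph{ii)} For every $u_0\in L^2$, there is exactly one weak solution of
\eqref{eq:NLS} on $[0,\infty)$ whose mass is non-increasing. It is strong
outside a finite set of times.

\emph{iii)} Every weak solution on $I$ is strong on a dense open subset of
$I$.
\end{theo}

The solution in ii) was constructed by Tao \cite{Tao09}. In the same paper,
he proved unconditional uniqueness for $n\ge5$ under the assumption of radial
symmetry. Theorem~\ref{theo:uniq} removes that assumption.

\begin{theo}[Weak limits]\label{theo:limits}
Let $n\ge5$, and let $u_k$ be weak solutions on a compact interval $I$,
bounded in $L^\infty(I;L^2)$. Then there is a weak solution $u$ such that,
along a subsequence, $u_k(t)\wto u(t)$ for every $t\in I$, and $u_k\to u$,
$F(u_k)\to F(u)$ in $L^1_{\rm loc}(I\times\R^n)$.
\end{theo}

\begin{cor}\label{cor:bound}
Let $n\ge5$ and let $\Phi\neq0$ be a bound state. If $\|\Phi(t_0)\|_{L^2}$ is
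close enough to $\sup_t\|\Phi(t)\|_{L^2}$, then the maximal strong solution
equal to $\Phi(t_0)$ at time $t_0$ coincides with $\Phi$ on its whole
lifespan, and scatters in neither time direction. In particular,
$\sup_t\|\Phi(t)\|_{L^2}\ge\|Q\|_{L^2}$. If the mass of $\Phi$ is constant,
then $\Phi$ is a global strong solution.
\end{cor}

\begin{rema*}
Theorem~\ref{theo:main} falls short of the full soliton resolution conjecture
for $n\ge5$ in two respects. First, we do not know whether \eqref{eq:strong}
holds for every sequence $t_k\to T$. Second, we do not classify bound states.
In particular, we do not exclude a bound state which loses mass by blowing up
and recovers it later. For this reason the sum in \eqref{eq:decomp} may be
infinite. If all bound states have constant mass, then by
Corollary~\ref{cor:bound} it has at most
$(\|u_0\|_{L^2}^2-\|u_+\|_{L^2}^2)/\|Q\|_{L^2}^2$ terms.
\end{rema*}

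\begin{rema*}
The proofs start from the double Duhamel argument of
\cite{Tao04,CKSTT,Tao07}, in which a Duhamel integral over the past is paired
with one over the future. We estimate this pairing by splitting the
nonlinearity according to its amplitude, as Keel and Tao \cite{KT} do for the
endpoint Strichartz estimate. The result is a sum over all scales, which need
not be bounded uniformly in time. The new points are the following. The
average in time of this sum is controlled by the mass alone. The sum is also
superadditive with respect to orthogonal frames, which allows us to treat
infinitely many profiles at once. Finally, the same estimate bounds the
$2$-variation of a Duhamel integral, and this gives uniqueness.
\end{rema*}

\tableofcontents

\section{Preliminary estimates}\label{sec:prelim}

From now on $n\ge5$, all solutions have mass at most $M$, and the constants
implicit in $\lesssim$ depend only on $n$ and $M$. We write
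$\<\cdot,\cdot\>$ for the inner product of $L^2(\R^n)$, and set
$p=2n/(n+4)\in(1,2)$. We denote by $P_N$ the Fourier multiplier
$\varphi(D/N)$, where $\varphi\in C_0^\infty$ equals $1$ on the unit ball.

\subsection{Classical estimates}

We have $\|U(s)f\|_{L^\infty}\lesssim|s|^{-n/2}\|f\|_{L^1}$. Hence for every
Schwartz function $f$,
\begin{equation}\label{eq:decay}
\|U(s)f\|_{L^{p'}}\le C_f(1+|s|)^{-2}.
\end{equation}
We use the homogeneous and inhomogeneous Strichartz estimates (see \cite{KT})
for the pairs $(\gamma,\gamma)$, $(4,\frac{2n}{n-1})$ and $(\infty,2)$. We
also use local smoothing \cite{CS}: for a bounded interval $I$ and a ball $B$,
\begin{equation}\label{eq:smoothing}
\|U(\cdot)f\|_{L^2(I;H^{1/2}(B))}\le C_{I,B}\|f\|_{L^2}.
\end{equation}
Since $\gamma>2$, the embedding $V^2\subset U^\gamma$ (see \cite{KoT,HHK})
gives, for every step function $y:\R\to L^2$,
\begin{equation}\label{eq:V2}
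\|U(t)y(t)\|_{L^\gamma_{t,x}}^2\lesssim\sup_t\|y(t)\|_{L^2}^2
+\sup_{a_0<\dots<a_L}\sum_{l<L}\|y(a_{l+1})-y(a_l)\|_{L^2}^2 .
\end{equation}
The linear profile decomposition reads as follows.

\begin{theo}[\cite{BV}; see also \cite{TVZ,KV}]\label{theo:profile}
Let $(f_k)$ be bounded in $L^2$. Along a subsequence, there are at most
countably many nonzero $\phi_j\in L^2$, frames $g^j_k$ and times $s^j_k$, with
either $s^j_k\equiv0$ or $s^j_k\to\pm\infty$, such that
$U(s^j_k)(g^j_k)^{-1}f_k\wto\phi_j$, and such that
$w^J_k=f_k-\sum_{j\le J}g^j_kU(-s^j_k)\phi_j$ satisfies
\[
\lim_{J\to\infty}\limsup_{k\to\infty}\|U(\cdot)w^J_k\|_{L^\gamma(\R\times\R^n)}=0,
\qquad
\|f_k\|_{L^2}^2=\sum_{j\le J}\|\phi_j\|_{L^2}^2+\|w^J_k\|_{L^2}^2+o(1).
\]
The frames for which $s^j_k\equiv0$ form an orthogonal family.
\end{theo}

Recall also from \cite{TVZ} that a sequence of operators of the form
$U(t_k)g_kU(s_k)$ either has a strongly convergent subsequence, or converges
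weakly to zero. For an orthogonal family, $(g^j_k)^{-1}g^l_k$ converges weakly
to zero if $j\ne l$.

\subsection{Sources}

We split the nonlinearity according to its size, in a way which is stable
under weak limits. The letters $r$ and $\tau$ always denote elements of
$2^\Z$.

\begin{defin}\label{def:source}
A \emph{source} is a function $G=\sum_rG_r$ on $\R\times\R^n$, given with a
decomposition $G_r=r^{-2-n/2}\theta_r$, such that almost everywhere
\[
\sum_r|\theta_r(s,x)|\le1,\qquad \sum_rm_r(s)\le2^nM,\qquad
\text{where }m_r(s):=r^{-n}\|\theta_r(s)\|_{L^1}.
\]
It is \emph{admissible} if the integrals $\int_a^bU(-s)G(s)\,ds$ are bounded
in $L^2$, uniformly in $a<b$.
\end{defin}

If $u$ is a weak solution on $I$, then $G=F(u)\1_I$ is a source, with
\begin{equation}\label{eq:level}
G_r=G\,\1_{\{r\le|u|^{-2/n}<2r\}},\qquad
m_r(s)\le2^n\int_{r\le|u(s)|^{-2/n}<2r}|u(s,x)|^2dx .
\end{equation}
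It is admissible by Duhamel's formula, with bound $2\sqrt M$. For a general
source, Jensen's inequality gives, for $1\le q\le2$ and any set $R\subset2^\Z$,
\begin{equation}\label{eq:Lq}
\Big\|\sum_{r\in R}G_r(s)\Big\|_{L^q}^q\le\sum_{r\in R}r^{\,n-q(2+n/2)}m_r(s).
\end{equation}
The exponent of $r$ equals $n/2-2$, $0$, $-2$ and $-4$ for $q=1$, $p$,
$\gamma'$ and $2$ respectively. In particular
$\|G\|_{L^\infty_tL^p_x}\lesssim1$, and by \eqref{eq:decay} the integrals
\[
\I^+G=\int_0^\infty U(-s)G(s)\,ds,\qquad \I^-G=\int_{-\infty}^0U(-s)G(s)\,ds,
\qquad \I G=\I^+G+\I^-G
\]
converge in $\mathcal S'$. If $G$ is admissible, they converge weakly in
$L^2$.

A frame $g=(\rho,x_0,\xi)$ acts on sources by
\[
g^*G(s,y)=\rho^{2+n/2}e^{-ix\cdot\xi+it|\xi|^2/2}G(t,x),\qquad
t=\rho^2s,\quad x=x_0+t\xi+\rho y ,
\]
the component of index $r$ of $g^*G$ being obtained from $G_{\rho r}$. Then
$g^*G$ is a source, and $g^{-1}\I^\pm G=\I^\pm g^*G$. Together with
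\eqref{eq:decay}, this shows that for every Schwartz function $f$,
\begin{equation}\label{eq:inout}
|\<\I^\pm G,gU(-s)f\>|\le C_f/|s|\qquad\text{if }\pm s<0,
\end{equation}
uniformly in $g$ and $G$.

\subsection{A double Duhamel estimate}

\begin{lem}\label{lem:bilinear}
There is $\delta\in(0,1/4]$, depending only on $n$, with the following
property. Set $\omega(a)=\min(a,1/a)^\delta$. Let $G$ be a source such that
$m_r,m_{r'}\le\eta\lesssim1$. Let $A,A'\subset[-\tau,\tau]$ be at distance at
least $\tau/2$ from each other, and set $\mu=\tau^{-1}\int_Am_r$,
$\mu'=\tau^{-1}\int_{A'}m_{r'}$. Then
\[
|\<\I(G_r\1_A),\I(G_{r'}\1_{A'})\>|\lesssim
\eta^\delta\,\omega(r^2/\tau)^2\,\omega(r'^2/\tau)^2\,(\mu\mu')^{1/2}.
\]
The same bound holds with $P_N$ applied to both factors.
\end{lem}

\begin{proof}
Let $X$ be the left hand side, $a=r/\sqrt\tau$ and $a'=r'/\sqrt\tau$. The
dispersive estimate and \eqref{eq:Lq} with $q=1$ give
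\[
X\lesssim(aa')^{n/2-2}\mu\mu'\lesssim\eta\,(aa')^{n/2-2}(\mu\mu')^{1/2}.
\]
Next, $\|\I(G_r\1_A)\|_{L^2}$ is controlled by the norm of $G_r\1_A$ in
$L^1_tL^2_x$, and also by its norm in $L^{4/3}_tL^{2n/(n+1)}_x$. By
\eqref{eq:Lq}, H\"older's inequality in time and $m_r\lesssim1$, these norms
are $\lesssim a^{-2}\mu^{1/2}$ and $\lesssim a^{-3/2}\mu^{1/2}$ respectively.
Hence
\[
X\lesssim a^{-3/2}a'^{-2}(\mu\mu')^{1/2},\qquad
X\lesssim a^{-2}a'^{-3/2}(\mu\mu')^{1/2}.
\]
Since $n>4$, the origin is interior to the triangle with vertices
$(\frac n2-2,\frac n2-2)$, $(-\frac32,-2)$ and $(-2,-\frac32)$. For $\delta$
small, weighted geometric means of the three bounds therefore give
$X\lesssim\eta^\delta a^{\pm4\delta}a'^{\pm4\delta}(\mu\mu')^{1/2}$ for all
four choices of signs. The last assertion holds because $P_N$ commutes with
$U$ and is uniformly bounded on every $L^q$.
\end{proof}

For a source $G$ and $h\in2^\Z\cup\{\infty\}$, we define
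\[
\mu_r(\tau)=\frac1\tau\int_{-\tau}^\tau m_r,\qquad
\sigma(\tau)^2=\sum_r\omega(r^2/\tau)\mu_r(\tau),\qquad
\Sigma(G,h)=\sum_\tau\Big(1+\frac\tau h\Big)^{-\delta}\sigma(\tau)^2 .
\]
Note that $\Sigma(g^*G,h/\rho^2)=\Sigma(G,h)$. We say that $G$ is
\emph{$h$-short} if it vanishes for $s>h$, or if it vanishes for $s<-h$. This
is no restriction when $h=\infty$. For a dyadic $K\ge1$, the \emph{local part}
of $G$ is
\[
G^K=\sum_rG_r\1_{\{|s|\le K\min(r^2,h)\}} .
\]

\begin{lem}\label{lem:DD}
Let $G$ be an admissible source.

\emph{i)} If $m_r\le\eta\lesssim1$ for all $r$, then
$|\<\I^+G,\I^-G\>|\lesssim\eta^\delta\,\Sigma(G,\infty)$.

\emph{ii)} Assume that $G$ is $h$-short and that $\Sigma=\Sigma(G,h)$ is
finite. Then $\|G^K\|_{L^{\gamma'}_{t,x}}^{\gamma'}\le C_K\Sigma$. Moreover, if
$\chi(x)=\int e^{ix\cdot\xi}d\nu(\xi)$ for a finite measure $\nu$, then
\begin{equation}\label{eq:far}
|\<\chi\,\I^+G,\I^-(G-G^K)\>|\lesssim\|\nu\|\,K^{-\delta}\,\Sigma .
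\end{equation}
\end{lem}

\begin{proof}
Let $\sigma_\pm(\tau)$ be defined like $\sigma(\tau)$, integrating only over
$\pm s>0$. The quadrant $\{s'<0<s\}$ is the disjoint union, over $\tau$, of
the rectangles
\[
(\tau/2,\tau]\times[-\tau,0)\quad\text{and}\quad(0,\tau/2]\times[-\tau,-\tau/2).
\]
Expand $\<\I^+G,\I^-G\>$ according to these rectangles and to the components
$G_r$, $G_{r'}$. Lemma~\ref{lem:bilinear} and the Cauchy--Schwarz inequality
in $r$ and $r'$ bound the result by
$C\eta^\delta\sum_\tau\sigma_+(\tau)\sigma_-(\tau)$. This proves i). To justify
the expansion, first restrict both integrals to bounded time intervals and
apply $P_N$, which maps $L^p$ to $L^2$; all sums then converge in $L^2$. Then
let $N\to\infty$, and remove the two time truncations one after the other, by
weak convergence.

For ii), set $\tau_r=K\min(r^2,h)$. By \eqref{eq:Lq},
\[
\|G^K\|_{L^{\gamma'}}^{\gamma'}\le\sum_r\frac{\tau_r}{r^2}\mu_r(\tau_r)
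\le C_K\sum_r\Big(1+\frac{\tau_r}h\Big)^{-\delta}\omega(r^2/\tau_r)\mu_r(\tau_r)
\le C_K\Sigma .
\]
In particular $G-G^K$ is admissible. Multiplying $\I^+G$ by $e^{ix\cdot\xi}$
amounts to applying a Galilean transformation to $G\1_{s>0}$, which does not
change $m_r$. It is therefore enough to prove \eqref{eq:far} for $\chi=1$. We
expand as before. Only the terms with $\tau>Kr'^2$ or $\tau>Kh$ are present.
In the first case, one of the two factors $\omega(r'^2/\tau)$ is at most
$K^{-\delta}$. So the left hand side of \eqref{eq:far} is
\[
\lesssim K^{-\delta}\sum_\tau\sigma_+(\tau)\sigma_-(\tau)
+\sum_{\tau>Kh}\sigma_+(\tau)\sigma_-(\tau).
\]
The terms with $\tau\le h$ in the first sum add up to $O(\Sigma)$. Let
$\tau>h$, and assume for instance that $G=0$ for $s>h$. Since
$\omega(r^2/\tau)\le(\tau/h)^\delta\omega(r^2/h)$, we have
\[
\sigma_+(\tau)^2\le(h/\tau)^{1-\delta}\sigma(h)^2\lesssim(h/\tau)^{1-\delta}\Sigma,
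\qquad \sigma_-(\tau)^2\lesssim(\tau/h)^\delta\Sigma .
\]
Thus $\sigma_+(\tau)\sigma_-(\tau)\lesssim(h/\tau)^\delta\Sigma$, and
\eqref{eq:far} follows.
\end{proof}

The quantity $\Sigma$ depends on the origin of time. It is bounded on average.
We write $G(t+\cdot)$ for the source translated in time.

\begin{lem}\label{lem:average}
For every source $G$,
\begin{equation}\label{eq:av1}
\int_\R\Sigma(G(t+\cdot),\infty)\,dt\lesssim\int_\R\sum_rm_r(s)\,ds .
\end{equation}
If $I$ is a bounded interval and $h\le4|I|$, then
\begin{equation}\label{eq:av2}
\int_I\Sigma(G(t+\cdot),h)\,dt\lesssim|I| .
\end{equation}
\end{lem}

\begin{proof}
The first bound follows from Fubini's theorem and
$\sum_\tau\omega(r^2/\tau)\lesssim1$. In \eqref{eq:av2}, the terms with
$\tau\le|I|$ only involve the restriction of $G$ to an interval of length
$3|I|$, and we apply \eqref{eq:av1} to this restriction. For the other terms,
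we use $\sigma(\tau)^2\lesssim1$ and
$\sum_{\tau>|I|}(h/\tau)^\delta\lesssim1$.
\end{proof}

\begin{rema}
The assumption $n\ge5$ means that a piece of the solution concentrated at a
scale $r$ produces a source of size $r^{n/2-2}$ in $L^1$. Its effect on larger
scales is then small, however long it lasts and however it moves. We have no
substitute for this property when $n\le4$.
\end{rema}

\section{Proof of Theorem~\ref{theo:uniq}: unconditional uniqueness}
\label{sec:uniq}

\begin{prop}\label{prop:epsreg}
There is $\e=\e(n,M)>0$ such that if $u$ is a weak solution on $I=[0,b]$ with
\[
\sup_{t\in I}\|u(t)-U(t)u(0)\|_{L^2}\le\e,\qquad
\|U(\cdot)u(0)\|_{L^\gamma(I\times\R^n)}\le\e,
\]
then $u\in L^\gamma(I\times\R^n)$. Consequently $u$ is a strong solution on
$I$.
\end{prop}

\begin{proof}
Let $G=F(u)\1_I$, decomposed as in \eqref{eq:level}. The set
$\{U(t)u(0)\}_{t\in I}$ is compact in $L^2$, and the measure of
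$\{|u(t)|>A\}$ is at most $M/A^2$. So if $\ell\in2^\Z$ is small enough, then
$m_r\lesssim\e^2$ for all $r\le\ell$. Fix such an $\ell$, and define
\[
\mathcal N(f)=\iint_{I\times\R^n}|f|^2\min(|f|^{4/n},\ell^{-2}),\qquad
S=\mathcal N(u)<\infty .
\]
We have $\mathcal N(f_1+f_2)\lesssim\mathcal N(f_1)+\mathcal N(f_2)$,
uniformly in $\ell$. We claim that
\begin{equation}\label{eq:boot}
S\le1\quad\Longrightarrow\quad S\lesssim\e^2+\e^{2\delta}S+S^{2/\gamma'} .
\end{equation}
The same then holds on every interval $[0,b']\subset I$. Since $2/\gamma'>1$,
a continuity argument gives $S\lesssim\e^2$ for $\e$ small, uniformly in
$\ell$. The proposition follows by letting $\ell\to0$.

To prove \eqref{eq:boot}, write $G=G^\flat+G^\sharp$, with
$G^\sharp=\sum_{r\le\ell}G_r$. By \eqref{eq:level},
\begin{equation}\label{eq:split}
\|G^\flat\|_{L^{\gamma'}_{t,x}}^{\gamma'}\le S,\qquad
\int_\R\sum_{r\le\ell}m_r\lesssim\ell^2S .
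\end{equation}
On $I$ we have $u(t)=U(t)u(0)+z(t)+U(t)y(t)$, where
\[
z(t)=-i\int_0^tU(t-s)G^\flat(s)\,ds,\qquad y(t)=-i\int_0^tU(-s)G^\sharp(s)\,ds .
\]
By the Strichartz estimates, $z$ has norm $O(S^{1/\gamma'})$ in
$L^\infty_tL^2_x\cap L^\gamma_{t,x}$. Therefore
$\sup_t\|y(t)\|_{L^2}\lesssim\e+S^{1/\gamma'}$. The function $y$ is defined on
$\R$, and is constant on each side of $I$.

Apply Lemma~\ref{lem:DD}~i) to the time translates of $G^\sharp\1_{[a,a']}$.
We obtain, for all $a<t<a'$,
\begin{equation}\label{eq:cross}
|\<y(a')-y(t),y(t)-y(a)\>|\le e(t):=C\e^{2\delta}\,\Sigma(G^\sharp(t+\cdot),\infty).
\end{equation}
By \eqref{eq:av1} and \eqref{eq:split}, $\int_\R e\lesssim\e^{2\delta}\ell^2S$.
So we can choose $t_0$ such that the grid $t_i=t_0+i\ell^2$, $i\in\Z$,
satisfies $\sum_ie(t_i)\lesssim\e^{2\delta}S$.

Let $a_0<\dots<a_L$ be points of the grid. Then
\begin{multline*}
\|y(a_L)-y(a_0)\|_{L^2}^2=\sum_{l<L}\|y(a_{l+1})-y(a_l)\|_{L^2}^2\\
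+2\operatorname{Re}\sum_{0<l<L}\<y(a_{l+1})-y(a_l),y(a_l)-y(a_0)\> .
\end{multline*}
By \eqref{eq:cross}, it follows that
\begin{equation}\label{eq:var}
\sum_{l<L}\|y(a_{l+1})-y(a_l)\|_{L^2}^2\lesssim
D:=\e^2+S^{2/\gamma'}+\e^{2\delta}S .
\end{equation}
Let $\bar y$ be the step function equal to $y(t_i)$ on $[t_i,t_{i+1})$. By
\eqref{eq:V2} and \eqref{eq:var},
\[
\mathcal N(U(t)\bar y(t))\le\|U(t)\bar y(t)\|_{L^\gamma_{t,x}}^\gamma
\lesssim D^{\gamma/2}\lesssim D .
\]
For $t\in(t_i,t_{i+1})$, \eqref{eq:cross} also gives
\[
\|y(t)-y(t_i)\|_{L^2}^2\le\|y(t_{i+1})-y(t_i)\|_{L^2}^2+2e(t).
\]
Integrating this inequality and using \eqref{eq:var}, we find
\[
\mathcal N\big(U(t)(y(t)-\bar y(t))\big)\le
\ell^{-2}\int_\R\|y-\bar y\|_{L^2}^2\,dt\lesssim D .
\]
Finally
$\mathcal N(U(\cdot)u(0))+\mathcal N(z)\lesssim\e^\gamma+S^{\gamma/\gamma'}\lesssim D$.
Hence $S\lesssim D$, which is \eqref{eq:boot}.
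\end{proof}

\begin{lem}\label{lem:criterion}
There is $\e_1=\e_1(n,M)>0$ such that if a weak solution satisfies
\[
\limsup_{t\downarrow t_0}\|u(t)\|_{L^2}^2\le\|u(t_0)\|_{L^2}^2+\e_1,
\]
then it is strong on $[t_0,t_1]$ for some $t_1>t_0$. The same holds to the
left of $t_0$.
\end{lem}

\begin{proof}
By weak continuity,
\[
\|u(t)-U(t-t_0)u(t_0)\|_{L^2}^2=\|u(t)\|_{L^2}^2-\|u(t_0)\|_{L^2}^2+o(1)
\quad\text{as }t\to t_0 .
\]
Take $\e_1=\e^2/2$ and apply Proposition~\ref{prop:epsreg} on a short
interval. The second assertion follows by time reversal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:uniq}]
Part i) follows from Lemma~\ref{lem:criterion} and the uniqueness of strong
solutions. For iii), in any open subinterval of $I$ choose a time at which the
mass is within $\e_1$ of its supremum over that subinterval. By the lemma, $u$
is strong near this time.

For ii), we follow the construction of \cite{Tao09}. If the strong solution
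blows up at $T_1<\infty$, then $u(t)$ has a weak limit $u(T_1)$ as
$t\uparrow T_1$, since $\d_tu$ is bounded in $H^{-2}$. By
Lemma~\ref{lem:criterion}, the mass drops by more than $\e_1$ at $T_1$. We
restart from $u(T_1)$. After at most $M/\e_1$ restarts, we obtain a weak
solution on $[0,\infty)$ with non-increasing mass. Conversely, any such
solution is strong to the right of every time, by the lemma. If two of them
agree on $[0,t_*)$, they agree at $t_*$ by weak continuity, hence also to the
right of $t_*$. This proves uniqueness.
\end{proof}

\section{The remainder in the profile decomposition}\label{sec:remainder}

The next proposition is the main step towards Theorems~\ref{theo:main} and
\ref{theo:limits}. It compares the remainder in the profile decomposition of
$\I^+G_k$ with the full integral $\I G_k$. In the applications, $\I G_k$ is a
difference of two free waves. In this section and the following ones, $G_k$
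denotes a sequence of sources, and $\theta_{k,r}$ their components.

\begin{prop}\label{prop:remainder}
Let $G_k$ be sources, admissible uniformly in $k$. Assume that $G_k$ is
$h_k$-short and that $\Sigma(G_k,h_k)\le A$. Let $(g^j_k)$ be an orthogonal
family such that $(g^j_k)^{-1}\I^+G_k\wto\phi_j$, and assume that
$w^J_k=\I^+G_k-\sum_{j\le J}g^j_k\phi_j$ satisfies
\begin{equation}\label{eq:backward}
\lim_{J\to\infty}\limsup_{k\to\infty}
\|U(\cdot)w^J_k\|_{L^\gamma(\R_-\times\R^n)}=0 .
\end{equation}
Let $\chi\equiv1$, or let $\chi\in C_0^\infty(\R^n)$ be real-valued. Then
along a subsequence,
\[
\lim_{J\to\infty}\limsup_{k\to\infty}
\Big|\int\chi|w^J_k|^2dx-\<\chi w^J_k,\I G_k\>\Big|=0 .
\]
\end{prop}

\begin{proof}
Write $\chi(x)=\int e^{ix\cdot\xi}d\nu(\xi)$. We pass to a subsequence so that
the following holds for every $j$.
\begin{itemize}
\item $h_k/(\rho^j_k)^2$ has a limit $h^j\in\{0\}\cup2^\Z\cup\{\infty\}$, and
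all the $G_k$ are short on the same side.
\item Each component of $(g^j_k)^*G_k$ converges weakly-$*$ in
$L^\infty(\R\times\R^n)$.
\item Multiplication by $\chi(x^j_k+\rho^j_k\,\cdot)$ converges strongly on
$L^2$ to multiplication by a function $\chi_j$.
\end{itemize}
The function $\chi_j$ is a constant, or is obtained from $\chi$ by a dilation
and a translation. So it is the Fourier transform of a measure of total
variation at most $\|\nu\|$.

The conditions of Definition~\ref{def:source} pass to weak-$*$ limits, so the
limits of the components define a source $H^j$. By \eqref{eq:Lq}, the
components with small $r$ are uniformly small in $L^\infty_tL^1_x$. Those with
large $r$ are uniformly small in $L^\infty_{t,x}$. Hence
$(g^j_k)^*G_k\to H^j$ weakly-$*$ in $L^\infty_tL^p_x$. It follows that $H^j$
is admissible and $h^j$-short. The same argument applies to the local parts.
By \eqref{eq:decay}, we get
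\begin{equation}\label{eq:limits}
\phi_j=\I^+H^j,\qquad
(g^j_k)^{-1}\I^-(G_k-G_k^K)\wto\I^-\big(H^j-(H^j)^K\big),
\end{equation}
where $(H^j)^K$ is defined with the parameter $h^j$. If $h^j=0$, then
$(H^j)^K=0$ and $H^j$ vanishes on a half-line, so one of the two limits in
\eqref{eq:limits} is zero. In that case we set $\Sigma(H^j,h^j)=0$.

\smallskip\noindent\emph{Step 1: superadditivity.} We claim that
\begin{equation}\label{eq:super}
\sum_j\Sigma(H^j,h^j)\le A .
\end{equation}
By definition,
\[
\Sigma(G_k,h_k)=\sum_{\tau,r}\Big(1+\frac\tau{h_k}\Big)^{-\delta}
\omega(r^2/\tau)\,\frac1{\tau r^n}\int_{-\tau}^{\tau}\int_{\R^n}|\theta_{k,r}| .
\]
By monotone convergence, it is enough to prove \eqref{eq:super} with finitely
many $j$, with finitely many pairs $(\tau,r)$ in each $\Sigma(H^j,h^j)$, and
with the space integrals restricted to a ball $\{|y|\le R\}$. By weak lower
semicontinuity of the $L^1$ norm, the truncated sum of index $j$ is at most
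the lower limit of a part of $\Sigma(G_k,h_k)$. This part involves the pairs
$((\rho^j_k)^2\tau,\rho^j_kr)$, and integrals over the tube
\[
|x-x^j_k-t\xi^j_k|\le R\rho^j_k .
\]
Consider two indices $j\neq l$, and pass to a subsequence along which
$\rho^j_k/\rho^l_k$ has a limit. If this limit is $0$ or $\infty$, the two
parts involve different pairs for large $k$. Otherwise, we rescale so that
$\rho^j_k=1$. By orthogonality,
$|x^j_k-x^l_k|+|\xi^j_k-\xi^l_k|\to\infty$. So on every bounded time interval,
the measure of the intersection of the two tubes goes to zero. Since
$|\theta_{k,r}|\le1$, the overlap between the two parts goes to zero. This
proves \eqref{eq:super}.

\smallskip\noindent\emph{Step 2: the remainder is orthogonal to the past.} Fix
$K$ and write
\begin{multline*}
\<\chi w^J_k,\I^-G_k\>=\<\chi w^J_k,\I^-G_k^K\>
+\<\chi\,\I^+G_k,\I^-(G_k-G_k^K)\>\\
-\sum_{j\le J}\<\chi g^j_k\phi_j,\I^-(G_k-G_k^K)\> .
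\end{multline*}
By Galilean invariance and Lemma~\ref{lem:DD}~ii), the first term is bounded
by
\[
\|\nu\|\,\|U(\cdot)w^J_k\|_{L^\gamma(\R_-\times\R^n)}\,(C_KA)^{1/\gamma'} .
\]
By \eqref{eq:far}, the second term is $O(\|\nu\|K^{-\delta}A)$. By
\eqref{eq:limits}, the sum converges as $k\to\infty$ to
\[
\sum_{j\le J}\big\<\chi_j\,\I^+H^j,\I^-\big(H^j-(H^j)^K\big)\big\> .
\]
We apply \eqref{eq:far} to each $H^j$, and use \eqref{eq:super}. This shows
that the last expression is $O(\|\nu\|K^{-\delta}A)$, \emph{uniformly in $J$}.
Now let $k\to\infty$, then $J\to\infty$, then $K\to\infty$. By
\eqref{eq:backward}, we obtain
\begin{equation}\label{eq:past}
\lim_{J\to\infty}\limsup_{k\to\infty}|\<\chi w^J_k,\I^-G_k\>|=0 .
\end{equation}

\smallskip\noindent\emph{Step 3: conclusion.} For $j\le J$ we have
$(g^j_k)^{-1}w^J_k\wto0$, hence
\[
\<\chi w^J_k,g^j_k\phi_j\>=\<(g^j_k)^{-1}w^J_k,\chi_j\phi_j\>+o(1)=o(1).
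\]
Therefore $\<\chi w^J_k,\I^+G_k\>=\int\chi|w^J_k|^2+o(1)$. Together with
\eqref{eq:past}, this proves the proposition.
\end{proof}

\section{Proof of Theorem~\ref{theo:limits}: weak limits of solutions}
\label{sec:limits}

Let $I=[a,b]$. Since $\d_tu_k$ is bounded in $L^\infty(I;H^{-2})$, we may
assume that $u_k(t)\wto u(t)$ for every $t$, with $u$ weakly continuous. Then
for fixed $N$, $P_Nu_k\to P_Nu$ pointwise and boundedly. We shall prove that
for every ball $B$,
\begin{equation}\label{eq:highfreq}
\sup_k\int_I\|(1-P_N)u_k(t)\|_{L^1(B)}\,dt\to0\quad\text{as }N\to\infty .
\end{equation}
This implies $u_k\to u$ in $L^1_{\rm loc}$. Since $F(u_k)$ is bounded in
$L^\infty_tL^p_x$ with $p>1$, it then converges to $F(u)$ in $L^1_{\rm loc}$,
and the theorem follows.

Let $G_k=F(u_k)\1_I$, and set
\[
z_k^-(t)=U(t-a)u_k(a),\quad z_k^+(t)=U(t-b)u_k(b),\quad
f_k(t)=\I^+\big(G_k(t+\cdot)\big).
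\]
By Duhamel's formula,
\begin{equation}\label{eq:duh}
u_k(t)=z_k^+(t)+if_k(t),\qquad
\I\big(G_k(t+\cdot)\big)=i\big(z_k^+(t)-z_k^-(t)\big).
\end{equation}

\smallskip\noindent\emph{Step 1: large velocities are rare.} For
$\psi\in C_0^\infty(\R^n)$, we claim that
\begin{equation}\label{eq:fast}
\sup_k\int_I\sup_{|\xi|\ge N}|\<f_k(t),e^{ix\cdot\xi}\psi\>|\,dt\to0
\quad\text{as }N\to\infty .
\end{equation}
Split $G_k$ into the components with $r>\ell$ and those with $r\le\ell$. By
\eqref{eq:Lq}, the first part is $O(\ell^{-2})$ in $L^\infty_tL^2_x$. By
\eqref{eq:smoothing} and Minkowski's inequality, its contribution to $f_k$ is
$O(\ell^{-2})$ in $L^2(I;H^{1/2}_{\rm loc})$. So its contribution to
\eqref{eq:fast} is $O(\ell^{-2}N^{-1/2})$. The second part is
$O(\ell^{n/2-2})$ in $L^\infty_tL^1_x$. Since $U(s)(e^{ix\cdot\xi}\psi)$ is
bounded in $L^\infty$ uniformly in $s$ and $\xi$, its contribution to
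\eqref{eq:fast} is $O(\ell^{n/2-2})$. Letting $N\to\infty$ and then $\ell\to0$
gives \eqref{eq:fast}.

\smallskip\noindent\emph{Step 2: choice of a time.} Suppose that
\eqref{eq:highfreq} fails. The integrand in \eqref{eq:highfreq} is bounded. So
after relabeling, there are $c>0$ and $N_k\to\infty$ such that
\begin{equation}\label{eq:bad}
\|(1-P_{N_k})u_k(t)\|_{L^1(B)}\ge c
\end{equation}
for all $t$ in a set of measure at least $c$. Let $\chi\in C_0^\infty$ be
nonnegative and equal to $1$ on $2B$, let $B'$ be a larger ball containing its
support, and let $h\in2^\Z$ satisfy $|I|\le h\le2|I|$. We use Chebyshev's
inequality in \eqref{eq:av2}, \eqref{eq:smoothing} and \eqref{eq:fast}. This
gives times $t_k$ satisfying \eqref{eq:bad}, such that
\begin{itemize}
\item[(a)] $\Sigma(G_k(t_k+\cdot),h)$ and $\|z_k^\pm(t_k)\|_{H^{1/2}(B')}$ are
bounded;
\item[(b)] $\sup_{|\xi|\ge N_k/2}|\<f_k(t_k),e^{ix\cdot\xi}\psi\>|\to0$ for
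every $\psi\in L^2$.
\end{itemize}
For (b), we apply a diagonal argument to a countable subset of $C_0^\infty$
which is dense in $L^2$, and we use that $f_k(t_k)$ is bounded in $L^2$.

\smallskip\noindent\emph{Step 3: contradiction.} Apply
Theorem~\ref{theo:profile} to $f_k(t_k)$. By \eqref{eq:inout}, there is no
profile with $s^j_k\to-\infty$. The free evolution of a profile with
$s^j_k\to+\infty$ goes to zero in $L^\gamma(\R_-\times\R^n)$. We include these
profiles in the remainder, and obtain
\[
f_k(t_k)=\sum_{j\le J}g^j_k\phi_j+w^J_k ,
\]
where $(g^j_k)$ is orthogonal and \eqref{eq:backward} holds. By (a),
Proposition~\ref{prop:remainder} applies.

By (a) and \eqref{eq:duh}, $\chi\,\I(G_k(t_k+\cdot))$ converges in $L^2$ along
a subsequence, say to $\zeta$. Functions of the form $\I^-H$ with
$H\in L^{\gamma'}_{t,x}$ are dense in $L^2$, and $\limsup_k\|w^J_k\|_{L^2}$ is
bounded in $J$. So \eqref{eq:backward} implies
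$\lim_J\limsup_k|\<w^J_k,\zeta\>|=0$. Proposition~\ref{prop:remainder} then
yields
\begin{equation}\label{eq:local}
\lim_{J\to\infty}\limsup_{k\to\infty}\|w^J_k\|_{L^2(2B)}=0 .
\end{equation}

We now apply $1-P_{N_k}$ to each term of
\[
u_k(t_k)=z_k^+(t_k)+i\sum_{j\le J}g^j_k\phi_j+iw^J_k ,
\]
and estimate the result in $L^1(B)$. The kernel of $P_{N_k}$ concentrates at
the origin, so the values of these functions outside $2B$ contribute $o(1)$.
The first term goes to zero by (a), and the last one is small by
\eqref{eq:local}. For the profiles, we may pass to a subsequence along which
the parameters have limits. If $\rho^j_k\to0$, or $\rho^j_k\to\infty$, or
$|x^j_k|\to\infty$, then $g^j_k\phi_j\to0$ in $L^1(2B)$. Otherwise $\rho^j_k$
and $x^j_k$ converge, with $\lim\rho^j_k>0$. Since $\phi_j\ne0$, (b) shows that
$|\xi^j_k|<N_k/2$ for large $k$. Hence $(1-P_{N_k})g^j_k\phi_j\to0$ in $L^2$.
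For $J$ large, this contradicts \eqref{eq:bad}, and \eqref{eq:highfreq} is
proved. \qed

\section{Proof of Theorem~\ref{theo:main}: resolution}\label{sec:main}

Let $G=F(u)\1_{[0,T)}$. By \eqref{eq:decay} and the conservation of mass,
$U(-t)u(t)$ converges weakly as $t\to T$, to $u_+=u_0-i\I G$. Let $t_k\to T$,
and set $G_k=G(t_k+\cdot)$ and $v_k=u(t_k)-U(t_k)u_+$. Then
\begin{equation}\label{eq:two}
v_k=i\I^+G_k=-i\I^-G_k+U(t_k)(u_0-u_+),
\end{equation}
and
\begin{equation}\label{eq:null}
U(-t_k)v_k\wto0,\qquad \|v_k\|_{L^2}^2\to\|u_0\|_{L^2}^2-\|u_+\|_{L^2}^2 .
\end{equation}
Apply Theorem~\ref{theo:profile} to $(v_k)$.

\subsection{Absence of quadratic oscillations}

Fix $j$, and let $\Gamma_k=U(-t_k)g^j_kU(-s^j_k)$. We have
\[
\<U(-t_k)v_k,\Gamma_k\phi_j\>\to\|\phi_j\|_{L^2}^2\ne0 .
\]
By \eqref{eq:null}, $\Gamma_k$ has no strongly convergent subsequence.
Therefore
\begin{equation}\label{eq:Gamma}
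\Gamma_k\wto0 .
\end{equation}
For every Schwartz function $f$, we have
$\<\phi_j,f\>=\lim\<v_k,g^j_kU(-s^j_k)f\>$. If $s^j_k\to-\infty$, this limit is
zero by \eqref{eq:inout} and the first identity in \eqref{eq:two}. If
$s^j_k\to+\infty$, it is zero by \eqref{eq:inout}, \eqref{eq:Gamma} and the
second identity in \eqref{eq:two}. Since $\phi_j\neq0$, we conclude that
$s^j_k\equiv0$ for all $j$.

\subsection{The profiles are bound states}

Fix $j$, and drop it from the notation for the frame. Define
\[
u_k(s,y)=\rho_k^{n/2}e^{-ix\cdot\xi_k+it|\xi_k|^2/2}u(t_k+t,x),\qquad
t=\rho_k^2s,\quad x=x_k+t\xi_k+\rho_ky .
\]
This is a solution of the equation on
$I_k=(-t_k/\rho_k^2,(T-t_k)/\rho_k^2)$. With
$H_k=F(u_k)\1_{I_k}=g_k^*G_k$, we have for $s\in I_k$
\begin{align*}
u_k(s)&=U(s)g_k^{-1}U(t_k)u_++i\int_s^\infty U(s-s')H_k(s')\,ds'\\
&=U(s)g_k^{-1}U(t_k)u_0-i\int_{-\infty}^sU(s-s')H_k(s')\,ds' .
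\end{align*}
The two right hand sides are defined, equal and bounded in $L^2$ for all
$s\in\R$. We use them to extend $u_k$ to $\R$.

Along a subsequence, $H_k\to H$ weakly-$*$ in $L^\infty_tL^p_x$, and the
endpoints of $I_k$ converge to those of an open interval $I_\infty$, possibly
empty. By \eqref{eq:Gamma}, the two free waves above converge weakly to zero.
By \eqref{eq:decay}, for every $s\in\R$,
\begin{equation}\label{eq:Phi}
u_k(s)\wto\Phi(s):=i\int_s^\infty U(s-s')H(s')\,ds'
=-i\int_{-\infty}^sU(s-s')H(s')\,ds' .
\end{equation}
In particular $\Phi$ is bounded and weakly continuous in $L^2$, and
$\Phi(0)=\phi_j$. Outside $I_\infty$ we have $H=0$, hence $\Phi=0$ by
\eqref{eq:Phi}. On $I_\infty$ we have $H=F(\Phi)$, by
Theorem~\ref{theo:limits}. Thus $\Phi$ is a weak solution on $\R$. By
\eqref{eq:Phi} and \eqref{eq:decay}, $U(-s)\Phi(s)\wto0$ as $s\to\pm\infty$. So
$\Phi_j:=\Phi$ is a bound state.

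Finally, $\Phi(0)\ne0$ forces $0\in I_\infty$, that is,
$\rho_k^2=O(\min(t_k,T-t_k))$. A diagonal extraction in $j$ completes the
proof of i).

\subsection{Strong convergence of the remainder}

For $t\in(0,T)$, let $h(t)$ be the smallest element of $2^\Z$ which is at
least $\min(t,T-t)$. The source $G(t+\cdot)$ is $h(t)$-short. Define
\[
E=\{t\in(0,T)\ ;\ \Sigma(G(t+\cdot),h(t))\le A\}.
\]
Near $T$, the function $h$ is constant on consecutive intervals $W$ of length
$h/2$. By \eqref{eq:av2}, $|W\setminus E|\lesssim|W|/A$ for each of them. These
lengths form a geometric sequence, so the lower density of $E$ at $T$ is at
least $1-C/A$. We take $A=C/\kappa$ and $E_\kappa=E$.

Assume that $t_k\in E_\kappa$. Proposition~\ref{prop:remainder} applies to the
decomposition of $\I^+G_k=-iv_k$ obtained above, with $\chi\equiv1$. Here
$\I G_k=iU(t_k)(u_+-u_0)$. By \eqref{eq:null} and \eqref{eq:Gamma},
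$U(-t_k)w^J_k\wto0$, so $\<w^J_k,\I G_k\>\to0$ for each $J$. Hence along a
subsequence,
\[
\lim_{J\to\infty}\limsup_{k\to\infty}\|w^J_k\|_{L^2}=0 .
\]
On the other hand, by Theorem~\ref{theo:profile} and \eqref{eq:null}, we have
before this last extraction
\[
\lim_{k\to\infty}\|w^J_k\|_{L^2}^2=\|u_0\|_{L^2}^2-\|u_+\|_{L^2}^2
-\sum_{j\le J}\|\Phi_j(0)\|_{L^2}^2 .
\]
So the extraction is not needed, and both assertions in \eqref{eq:strong}
follow. \qed

\section{Bound states}\label{sec:bound}

We prove Corollary~\ref{cor:bound}. Let $M=\sup_t\|\Phi(t)\|_{L^2}^2$, and let
$t_0$ satisfy
\[
\|\Phi(t_0)\|_{L^2}^2>\max(M-\e_1,0),
\]
where $\e_1$ is given by Lemma~\ref{lem:criterion}. Let $\Psi$ be the maximal
strong solution such that $\Psi(t_0)=\Phi(t_0)$, and let $I$ be its lifespan.
The set $\{t\in I\ ;\ \Phi(t)=\Psi(t)\}$ is closed in $I$, by weak continuity.
At each of its points, the mass of $\Phi$ exceeds $M-\e_1$, because the mass
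of $\Psi$ is conserved. By Lemma~\ref{lem:criterion}, $\Phi$ is strong near
such a point. So the set is also open, and $\Phi=\Psi$ on $I$.

If $\Psi$ scattered as $t\to+\infty$ or as $t\to-\infty$, then $U(-t)\Phi(t)$
would converge strongly to a nonzero limit. This contradicts
Definition~\ref{def:weak}. By \cite{Dodson}, it follows that
$\|\Phi(t_0)\|_{L^2}\ge\|Q\|_{L^2}$. Finally, if the mass of $\Phi$ is
constant, then Lemma~\ref{lem:criterion} applies at every time, and $\Phi$ is
a global strong solution. \qed

\begin{rema*}
The sign of the nonlinearity is used only through the value of the threshold
$\|Q\|_{L^2}$. Theorems~\ref{theo:uniq} and \ref{theo:limits} also hold in the
defocusing case, with the same proofs.
\end{rema*}

\end{document}
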